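# Riesz potential bounds for the gradient in nonlocal $p$-Laplace equations with Dini coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound $|\nabla u|^{p-1}$ pointwise by the Riesz potential of order $\gamma=sp-p+1$ of the data, for equations of fractional $p$-Laplace type. The estimate holds for every $p>1$ with $\gamma>0$. The coefficient need only be close to translation invariant in a Dini mean sense, at the point considered. For $p=2$ this weakens the Hölder assumption of Kuusi, Nowak and Sire. For $p>2$ it improves the Wolff potential estimate of Li and Zhang, already for constant coefficients. Examples show that neither the Dini condition nor the exponent in the potential can be improved.

## 1. Introduction

Throughout, $n\ge2$, $0<s<1$, $p>1$, and
$$\gamma:=sp-p+1>0 .$$
Thus $\gamma\in(0,1)$, and $\gamma=2s-1$ when $p=2$. We write $J(t)=|t|^{p-2}t$ for scalars and vectors, and
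$$h=x-y,\qquad \delta u=u(x)-u(y),\qquad d\nu=\frac{dx\,dy}{|h|^{n+sp}},\qquad d\pi=\frac{dy}{(1+|y|)^{n+sp}} .$$
A *coefficient* is a symmetric measurable function $A:\mathbb R^n\times\mathbb R^n\to[\Lambda^{-1},\Lambda]$. Let $\mathcal K$ be the set of even measurable functions $a:\mathbb R^n\to[\Lambda^{-1},\Lambda]$, identified with the coefficients $a(x-y)$. Put
$$\langle\mathcal L_Au,\varphi\rangle=\iint A\,J(\delta u)\,\delta\varphi\,d\nu,\qquad \mathcal T=L^{p-1}(\pi).$$

Let $\mu$ be a signed Radon measure on an open set $\Omega$. A *weak solution* of $\mathcal L_Au=\mu$ is a function $u\in W^{s,p}_{\rm loc}(\Omega)\cap\mathcal T$ satisfying the equation for all $\varphi\in C_c^\infty(\Omega)$. A *limit solution* is a limit in $\mathcal T$ of weak solutions with data $\mu_j$ such that $\limsup_j|\mu_j|(B)\le|\mu|(\overline B)$ for all balls $B\Subset\Omega$. Weak solutions and the SOLA of [KMS, KNS, LZ] are limit solutions. The truncated Riesz potential is
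$$\mathbf I(x_0,R)=\int_0^R\frac{|\mu|(B_r(x_0))}{r^{n-\gamma}}\frac{dr}r .$$

### Previous results

* Kuusi, Nowak and Sire [KNS, Theorem 1.9] bounded $|\nabla u|$ by $\mathbf I$ and lower order terms when $p=2$ and $|A(x+z,y+z)-A(x,y)|\le C|z|^\alpha$. In their §1.4 they asked whether a Dini condition suffices, whether the integral Hölder condition of Fernández-Real and Ros-Oton [FR] suffices, and whether there is a counterpart for $p\ne2$.
* Diening, Kim, Lee and Nowak [DKLN] proved the Riesz estimate for translation invariant equations with a Lipschitz, strongly monotone nonlinearity. This excludes $J$ when $p\neq2$.
* For $p>2$ and $A\equiv1$, Li and Zhang [LZ] bounded $|\nabla u|$ by the Wolff potential $\mathbf W(x_0,R)=\int_0^R\big(r^{\gamma-n}|\mu|(B_r(x_0))\big)^{1/(p-1)}dr/r$.
* Gradient Hölder regularity for the fractional $p$-Laplacian is due to Giovagnoli, Jesus and Silvestre [GJS] for $2\le p<2/(1-s)$. The singular case is treated in [S].

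For local $p$-Laplace equations, Riesz estimates go back to [DM, KM1].

### Results

We measure the distance from translation invariance at scale $r$ by
$$\omega(x_0,r)^2=\inf_{a\in\mathcal K}\ r^{-n}\int_{B_r(x_0)}\int_{\mathbb R^n}|A(x,y)-a(h)|^2\min\Big\{\Big(\frac{|h|}r\Big)^{1-\gamma},\Big(\frac r{|h|}\Big)^{\gamma}\Big\}\frac{dy\,dx}{|h|^n},$$
and set $\mathbf D(x_0,R)=\int_0^R\omega(x_0,r)\,dr/r$. Finiteness of $\mathbf D$ is a nonlocal version of the Dini mean oscillation condition of [DK]. The kernel $a$ may be rough and may change with $r$.

**Theorem 1.** Let $u$ be a limit solution of $\mathcal L_Au=\mu$ in $\Omega\supset B_R(x_0)$. Suppose $\mathbf I(x_0,R)$ and $\mathbf D(x_0,R)$ are finite. Then there is an affine function $\ell_{x_0}$ with
$$r^{-n}\int_{B_r(x_0)}|u-\ell_{x_0}|^{p-1}=o(r^{p-1})\qquad(r\to0).$$
Its slope $\nabla u(x_0)$ satisfies, for every $c\in\mathbb R$,
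$$|\nabla u(x_0)|^{p-1}\le Ce^{C\mathbf D(x_0,R)}\Big(\mathbf I(x_0,R)+R^\gamma\int_{\mathbb R^n}\frac{|u(y)-c|^{p-1}}{(R+|y-x_0|)^{n+sp}}\,dy\Big),\tag{1.1}$$
where $C=C(n,s,p,\Lambda)$.

The slope is the approximate gradient. It therefore agrees a.e. with the weak gradient whenever $u\in W^{1,1}_{\rm loc}$.

**Corollary 2.** Let $u$ be a limit solution in $\Omega$, and suppose $\mathbf D(x,r)\to0$ locally uniformly as $r\to0$.

1. If $p>2-\gamma/n$, then $u\in W^{1,1}_{\rm loc}(\Omega)$.
2. If $\mathbf I(x,r)\to0$ locally uniformly, then $u\in C^1(\Omega)$. In particular this holds when $\mu\in L^{n/\gamma,1}_{\rm loc}$.
3. If locally $\mathbf I(x,r)+\mathbf D(x,r)\le Cr^\beta$ with $\beta>0$, then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ for some $\alpha>0$.

**Theorem 3 (sharpness).**

1. Let $\varpi:(0,\infty)\to(0,1]$ be nondecreasing, with $t^{-\gamma/2}\varpi(t)$ nonincreasing and $\int_0^1\varpi\,dt/t=\infty$. There are a coefficient $\frac12\le A\le2$ with $|A(X)-A(Y)|\le\varpi(|X-Y|)$ on $\mathbb R^{2n}$, and a weak solution of $\mathcal L_Au=0$ in $\mathbb R^n$, such that $|\nabla u(x)|\to\infty$ as $x_1\to0$.
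2. For every $\tau>1$ there is a weak solution of $\mathcal L_1u=\mu$ in $\mathbb R^n$ such that $|\nabla u(x)|\to\infty$ as $x_1\to0$, although $\sup_x\int_0^1\big(r^{\gamma-n}|\mu|(B_r(x))\big)^\tau dr/r<\infty$.

### What is new

*Coefficients.* Suppose $|A(x+z,y+z)-A(x,y)|\le\varpi(|z|)$ whenever all four points lie in $B_R(x_0)$, with $\varpi$ nondecreasing. Take $a(h)=\frac12(A(x_0,x_0+h)+A(x_0,x_0-h))$. Then $|A(x,y)-a(h)|\le\varpi(r)+\varpi(|h|)$ for $x\in B_r(x_0)$ and $r,|h|<R/2$. Hence
$$\omega(x_0,r)\le C\sum_{k\ge0,\ 2^kr\le R}2^{-k\gamma/2}\varpi(2^kr)+C(r/R)^{\gamma/2},\qquad \mathbf D(x_0,R)\le C+C\int_0^R\varpi(t)\frac{dt}t .$$
The conditions of [FR] give Hölder bounds for the same differences, averaged over dyadic annuli in $h$. Since $A$ is bounded, the computation then applies with $\varpi(t)=Ct^{\alpha/2}$. So the case $p=2$ of Theorem 1 contains [KNS, Theorem 1.9] and settles the first two questions above for the potential estimate.

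*The case $p>2$.* Here $\mathbf I(x_0,R)^{1/(p-1)}\le C\mathbf W(x_0,2R)$. If $r^{\gamma-n}|\mu|(B_r(x_0))\approx|\log r|^{1-p}$, then $\mathbf I$ is finite while $\mathbf W$ is infinite. Thus (1.1) is strictly stronger than the estimate of [LZ], even for $A\equiv1$.

*The case $p<2$.* To my knowledge no gradient potential estimate was known. We need no lower bound on $p$ other than $p>1$.

We do not treat the general nonlinearities of [DKLN], and we do not claim that the constants are stable as $s\to1$.

### Method and credit

We iterate an affine excess, as in [KNS, LZ], but measure it at the level of the flux $J$, so that $\mu$ enters linearly. The separation into a linearizable and a degenerate regime follows [KM1, KM2]. Large slopes are also treated separately in [LZ, S]. The truncation method is from [BG], and the shifted power functions are from [DE].

The route through improvement of flatness and a Liouville theorem, proved at a point of maximal gradient, appears in [S]. We need it for rough kernels and all $p$, and give full proofs. Only textbook results are used without proof.

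## 2. Preliminaries

Constants, including those implicit in $\approx$, depend only on $n,s,p,\Lambda$ unless stated otherwise. Put
$$\sigma=1+\gamma,\qquad Q=2n/\gamma,\qquad p_-=\min\{1,p-1\},\qquad p_+=\max\{1,p-1\}.$$
Let $T_k$ denote truncation at levels $\pm k$, and write $B^2=B\times B$. Affine functions $\ell,\ell',\ell_k$ have slopes $q,q',q_k$.

For $\alpha,t\ge0$ let $\phi_\alpha(t)=(\alpha+t)^{p-2}t$, which is increasing in $t$. We use the elementary inequalities
$$\min\{c,c^{p-1}\}\phi_\alpha(t)\le\phi_\alpha(ct)\le\max\{c,c^{p-1}\}\phi_\alpha(t),\qquad |J(\xi+\xi')-J(\xi)|\approx\phi_{|\xi|}(|\xi'|),\tag{2.1}$$
$$t^{p-1}\le C\big(\phi_\alpha(t)+\phi_\alpha(t)^{p_-}\big)\qquad(\alpha\le1),\tag{2.2}$$
$$b\,\alpha^{p-1}t\le\varepsilon\phi_\alpha(t)t+C_\varepsilon b^2\alpha^p\qquad(0\le b\le\Lambda).\tag{2.3}$$
For (2.3), distinguish $t\le Kb\alpha$ from $t>Kb\alpha$, with $K$ large. In the second case $\phi_\alpha(t)\ge cK^{p_-}b\alpha^{p-1}$.

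By mollification, a weak solution in $B_1$ satisfies $|\langle\mathcal L_Au,\varphi\rangle|\le\|\varphi\|_\infty|\mu|(B_1)$ for bounded $\varphi\in W^{s,p}$ with compact support in $B_1$.

Affine functions belong to $\mathcal T$ and satisfy $\mathcal L_a\ell=0$ for $a\in\mathcal K$. Indeed, the integral converges absolutely for smooth $\varphi$, and $\int(\varphi(y+h)-\varphi(y))\,dy=0$.

Write $\omega=\omega(0,1)$ and $d\nu_1=|h|^{p-1}\min\{1,|h|\}\,d\nu$. The measure $\nu_1$ is finite on $B_1\times\mathbb R^n$, and
$$\omega=\min_{a\in\mathcal K}\|A-a\|_{L^2(B_1\times\mathbb R^n,\nu_1)} .$$
Since $\mathcal K$ is weak-$*$ compact, we have:

**(W)** If coefficients $A_j$ satisfy $\omega_j\to0$, a subsequence converges weak-$*$ in $L^\infty(B_1\times\mathbb R^n)$ to some $a\in\mathcal K$.

### The excess

Define
$$E(u,\ell;x_0,r)=r^\gamma\sup_{z\in B_r(x_0)}\int_{\mathbb R^n}\frac{|J(u(y)-\ell(z))-J(\ell(y)-\ell(z))|}{(r+|y-x_0|)^{n+sp}}\,dy .$$
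We omit $x_0$ when it is $0$, and also $r$ when it is $1$.

The map $u\mapsto c\,u(x_0+r\,\cdot)/r$ reduces any ball to $B_1$. It multiplies each of $E$, $|q|^{p-1}$ and $r^{\gamma-n}|\mu|(B_r(x_0))$ by $c^{p-1}$, and it preserves $\omega$. We may also rotate and add constants. The excess has the following properties.

**(E1)** If $B_\rho(x_1)\subset B_r(x_0)$, then $E(u,\ell;x_1,\rho)\le C(r/\rho)^{n+sp}E(u,\ell;x_0,r)$.

**(E2)** $\int_{B_1}\phi_{|q|}(|u-\ell|)\le CE(u,\ell)$. For $q\ne0$, use (2.1) and the two points $z=\pm q/(2|q|)$.

**(E3)** $E(u,\ell;r)$ is jointly continuous in $u\in\mathcal T$, $\ell$ and $r>0$, by generalized dominated convergence.

**Lemma 2.1.** Let $r_k/K\le r_{k+1}\le r_k/2$, $E_k=E(u,\ell_k;r_k)$ and $\Sigma_k=\sum_{i\ge k}E_i$. Suppose that
$$|J(q_{k+1})-J(q_k)|\le KE_k,\qquad |q_0|^{p-1}+\Sigma_0\le P,\qquad 0<P<\infty .$$
Then $\ell_k$ converges to an affine function $\ell_*$, and
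$$r^{1-p-n}\int_{B_r}|u-\ell_*|^{p-1}\le C(K)\,P\,(\Sigma_k/P)^{p_-}\qquad(r_{k+1}\le r\le r_k).$$

*Proof.* Normalize $KP=1$, so that $|q_k|\le1$. The slopes converge to some $q_*$ with $|J(q_*)-J(q_k)|\le K\Sigma_k$. By (E2), (2.1), (2.2) and Jensen's inequality,
$$r_k^{1-p-n}\int_{B_{r_k}}|u-\ell_k|^{p-1}+|q_*-q_k|^{p-1}\le C\Sigma_k^{p_-}.$$
Comparing $\ell_k$ and $\ell_{k+1}$ on $B_{r_{k+1}}$ gives $|\ell_{k+1}(0)-\ell_k(0)|\le Cr_k\Sigma_k^{p_-/(p-1)}$. Summing these bounds proves the lemma. ∎

## 3. Compactness, uniformly in the slope

Let $u$ be a weak solution in $B_1$. Suppose that either $q=\lambda e_1$ with $\lambda\ge1$, or $\ell=0$ and $\lambda=1$. We call $(u,\ell)$ *normalized* if
$$E(u,\ell)\le\lambda^{p-2},\qquad|\mu|(B_1)\le\lambda^{p-2},\qquad|q|\,\omega\le1 .$$
Set $w=u-\ell$, $N=\max\{1,|w(x)|,|w(y)|\}$, and
$$\Phi=\lambda^{2-p}\big(J(\delta u)-J(\delta\ell)\big),\qquad g_h(t)=\lambda^{2-p}\phi_{|q\cdot h|}(t),\qquad G(t)=\lambda^{2-p}\phi_{|q|}(t).$$
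Then $\Phi$ has the sign of $\delta w$, $|\Phi|\approx g_h(|\delta w|)$, and $G(1)\approx1$. By the normalization and (E2),
$$\sup_{x\in B_1}\int g_{x-y}(|w(y)|)\,d\pi(y)+\int_{B_1}G(|w|)\le C.\tag{3.1}$$

Let $\Theta(h)=\max\{1,(|h_1|/|h|)^{p-2}\}$, which is integrable on spheres because $p>1$. Let $\Gamma=\{|h_1|\ge|h|/2\}$. Then
$$c\,\mathbf 1_\Gamma(h)|h|^{p-1}G(t)\le g_h(|h|t)\le\Theta(h)|h|^{p-1}G(t),\qquad g_h(t)\le\Theta(h)\max\{1,|h|^{p-2}\}G(t).\tag{3.2}$$
With $a\in\mathcal K$ realizing $\omega$, the equation reads
$$\iint A\Phi\,\delta\varphi\,d\nu=\lambda^{2-p}\langle\mathcal L_Au,\varphi\rangle-\lambda^{2-p}\iint(A-a)J(\delta\ell)\,\delta\varphi\,d\nu.\tag{3.3}$$

**Lemma 3.1.** Fix $\rho<1$. The following statements hold uniformly over all normalized pairs.

1. For $k\ge1$ and $\beta>0$,
$$\iint_{B_\rho^2}|\Phi||\delta T_kw|\,d\nu\le C_\rho k,\qquad\iint_{B_\rho^2}\frac{|\Phi||\delta w|}{N^{1+\beta}}\,d\nu\le C_{\rho,\beta},\qquad|B_\rho\cap\{|w|>2k\}|\le\frac{C_\rho}{G(k)^{1+\gamma/n}}.$$
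2. The functions $G(|w|)$ on $B_\rho$, and $\Phi\,|h|^{1-n-sp}$ on $B_\rho^2$, are uniformly integrable.
3. Every sequence of such functions $w$ has a subsequence converging a.e. in $B_1$ to a finite limit.
4. The functions $y\mapsto g_{z-y}(|w(y)|)$, for $z\in B_1$, are uniformly integrable on $B_{1/2}$.

*Proof.* Put $F(\rho)=\iint_{B_\rho^2}|\Phi||h|\,d\nu$, which is finite by Hölder's inequality. Take $\frac12\le\rho<\rho'<1$ and set
$$d=(\rho'-\rho)/3,\qquad M=Cd^{-C}(1+F(\rho')),$$
with $C$ large.

*Step 1: truncated energy.* Let $\eta$ be a cutoff equal to $1$ on $B_{\rho+d}$ and supported in $B_{\rho+2d}$. Use $\varphi=\eta T_kw$ in (3.3). On $B_{\rho'}^2$ write
$$\delta\varphi=\bar\eta\,\delta T_kw+\overline{T_kw}\,\delta\eta,$$
where a bar denotes the mean of the values at $x$ and $y$.

On the left of (3.3), the first summand contributes at least $\Lambda^{-1}\iint_{B_{\rho'}^2}\bar\eta|\Phi||\delta T_kw|\,d\nu$. The second contributes at most $Ckd^{-1}F(\rho')$ in absolute value. Outside $B_{\rho'}^2$ we have $|h|\ge d$ wherever $\delta\varphi\neq0$, and
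$$|\Phi|\le Cg_h(|w(x)|)+Cg_h(|w(y)|).$$
By (3.1) and (3.2), this region contributes at most $Ckd^{-C}$.

On the right of (3.3), the first term is at most $k$. In the second term, apply (2.3) to the part containing $\bar\eta\,\delta T_kw$. After absorption on the left, it leaves $C\lambda^{2-p}|q|^p\omega^2\le C$. The rest of $\delta\varphi$ is bounded by $Ckd^{-1}\min\{1,|h|\}$, so it contributes at most $Ckd^{-1}\lambda^{2-p}|q|^{p-1}\omega\le Ckd^{-1}$. Therefore
$$\iint_{B_{\rho+d}^2}|\Phi||\delta T_kw|\,d\nu\le kM,\qquad\iint_{B_{\rho+d}^2}\frac{|\Phi||\delta w|}{N^{1+\beta}}\,d\nu\le C_\beta M.\tag{3.4}$$
The second bound follows from the first by summing over the sets $\{k/2\le N<k\}$ with $k$ dyadic.

*Step 2: level sets.* Let $Z$ be either $T_kw/k$ or $\min\{(|w|/k-1)_+,1\}$. Then $k|\delta Z|\le|\delta T_{2k}w|$. If $h\in\Gamma$ and $|\delta Z|\ge|h|$, then $|\Phi|\ge c|h|^{p-1}G(k)$ by (3.2). Use (3.4) on this set, and the local integrability of $|h|^{1-\gamma-n}$ where $|\delta Z|<|h|$. This gives
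$$\iint_{B_{\rho+d}^2}\mathbf 1_\Gamma(h)\frac{|\delta Z|}{|h|^{n+\gamma}}\,dx\,dy\le\frac{CM}{G(k)}+C|B_1\cap\{Z\ne0\}|.$$
Let $Z_t(x)$ be the mean of $Z$ over $x+(\Gamma\cap B_t)$. For $t\le d$ it follows that
$$\|Z-Z_t\|_{L^1(B_\rho)}\le Ct^\gamma\big(M/G(k)+|B_1\cap\{Z\ne0\}|\big).\tag{3.5}$$

Take the second choice of $Z$. By (3.1), $|B_1\cap\{Z\ne0\}|\le C/G(k)$. Let $t=C'G(k)^{-1/n}$ with $C'$ large. If $t\le d$, then $Z_t\le\frac12$ on $B_\rho$, and (3.5) gives
$$|B_\rho\cap\{|w|>2k\}|\le CM\,G(k)^{-1-\gamma/n}.\tag{3.6}$$
If $t>d$, then (3.6) follows from the bound $C/G(k)\le C(t/d)^\gamma/G(k)$.

Take the geometric mean of (3.6) and the bound $C/G(k)$, and sum over dyadic $k$. With $\xi=\gamma/(4n)$ we obtain
$$\int_{B_\rho}G(|w|)^{1+\xi}\le CM^{1/2}.\tag{3.7}$$

*Step 3: closing the estimate.* Let $\beta=\xi p_-/(2p_+)$ and $K\ge1$. By (2.1), $G(KN^{1+\beta})\le CK^{p_+}G(N)^{1+\xi/2}$. Distinguishing whether $|\delta w|\ge KN^{1+\beta}|h|$ or not, we get
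$$|\Phi||h|\le\frac1K\frac{|\Phi||\delta w|}{N^{1+\beta}}+CK^{p_+}|h|^p\Theta(h)\,G(N)^{1+\xi/2}.\tag{3.8}$$
The measure $|h|^p\Theta\,d\nu$ on $B_1^2$ has bounded marginal densities. Hence (3.4) and (3.7) give $F(\rho)\le CM/K+CK^{p_+}M^{1/2}$. Choosing $K=M^{1/(4p_+)}$,
$$1+F(\rho)\le C(\rho'-\rho)^{-C}(1+F(\rho'))^{1-1/(4p_+)}.$$
Take logarithms and iterate along the radii $\rho+(1-2^{-i})(1-\rho)/2$, on which $F$ is bounded. This yields $F(\rho)\le C_\rho$ for every $\rho<1$, so we may take $M\le C_\rho$ above.

Statement 1 is now (3.4) and (3.6). Statement 2 follows from (3.7) and (3.8), since $K$ is arbitrary.

For statement 3, apply (3.5) to $Z=T_kw/k$. For fixed $t$ the functions $Z_t$ are equicontinuous, so the truncations $T_kw$ are precompact in $L^1_{\rm loc}(B_1)$. Also $|B_1\cap\{|w|>k\}|\le Ck^{-p_-}$. A diagonal argument concludes.

*Step 4: a trace estimate.* If $p\ge2$ or $q=0$, then $g_h\le CG$ for $|h|\le2$, and statement 4 follows from statement 2. So let $p<2$ and $q=\lambda e_1$.

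Fix $1\le k\le\lambda$, so that $G(k)\approx k$, and put $t_0=k/\lambda$. Let $Z$ be the second choice in Step 2. Let $Y=\eta Z$, where $\eta\in C_c^\infty(B_{3/4})$ equals $1$ on $B_{1/2}$. We have $\|Z\|_{L^2(B_1)}^2\le C/k$ and
$$|\Phi|\ge c\,g_h(k|\delta Z|)\ge c(|h|+t_0)^{p-2}k|\delta Z|.$$
Statement 1 therefore gives $\iint_{B_{7/8}^2}(|h|+t_0)^{p-2}|\delta Z|^2d\nu\le C/k$. Consequently
$$t^{-n}\int_{B_t}\|Y(\cdot+h)-Y\|_2^2\,dh\le Ct^\sigma/k\qquad(t_0\le t\le1).$$
Averaging the triangle inequality over $h\in B_{t/2}(te_1/2)$ gives $\|Y(\cdot+te_1)-Y\|_2^2\le Ct^\sigma/k$.

Let $\Psi(t)$ be the supremum of $t^{-1/2}\|Y\|_{L^2(S)}$ over the slabs $S=\{b<y_1<b+t\}$. Comparing $S$ with $S+te_1$ gives
$$\Psi(t)\le\Psi(2t)+Ct^{\gamma/2}k^{-1/2}\qquad(t_0\le t\le1).$$
Since $\Psi(t)\le Ck^{-1/2}$ for $t\ge1$, the same bound holds for all $t\ge t_0$. Together with statement 1, this gives
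$$|B_{1/2}\cap\{|w|>2k\}\cap\{|y_1-z_1|<t\}|\le Ck^{-1}\min\{t,k^{-\gamma/n}\}\qquad(t\ge t_0).$$
On $\{2k<|w|\le4k\}$ we have $g_{z-y}(|w|)\le Ck(|y_1-z_1|+t_0)^{p-2}$. Thus
$$\int_{B_{1/2}\cap\{2k<|w|\le4k\}}g_{z-y}(|w|)\,dy\le C\sum_{t=2^it_0,\ i\ge0}t^{p-2}\min\{t,k^{-\gamma/n}\}\le Ck^{-(p-1)\gamma/n}.$$
This is summable over dyadic $k$. On $\{|w|>\lambda\}$ the integrand is at most $CG(|w|)$. On $\{|w|\le K\}$ it is at most $K|y_1-z_1|^{p-2}$. These three bounds prove statement 4. ∎

## 4. The flat regime

**Lemma 4.1.** Let $a\in\mathcal K$, $\kappa(h)=a(h)|h_1|^{p-2}|h|^{-n-sp}$, and $LV={\rm p.v.}\int(V-V(\cdot+h))\kappa(h)\,dh$. Suppose that $W$ is supported in $B_1$,
$$\|W\|_{L^1}+\sup_{x\in B_1}\int|x_1-y_1|^{p-2}|W(y)|\,dy\le1,$$
and $|LW|\le1$ in $B_{1/2}$ in the sense of distributions. Then $\|W\|_{C^{1,\gamma}(B_{1/4})}\le C$.

*Proof.* The operator $L$ has order $\sigma$. Let $\Delta_j$ be the Littlewood–Paley blocks and $\mathcal C^t=B^t_{\infty,\infty}(\mathbb R^n)$. We first claim that
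$$\|\Delta_jV\|_\infty\le C2^{-j\sigma}\|\Delta_jLV\|_\infty\qquad(V\in L^1,\ j\ge1).\tag{4.1}$$
Let $\psi$ be the symbol of $L$ and $\chi$ a smooth cutoff to an annulus. The class of kernels is scale invariant, so it suffices to bound $\|\mathcal F^{-1}(\chi/\psi)\|_{L^1}$.

Split $\psi=\psi_1+\psi_2$ according to $|h|<1$ and $|h|\ge1$. On the annulus, $\psi_1\ge c$ and all derivatives of $\psi_1$ are bounded. Hence $\|\mathcal F^{-1}(\chi e^{-t\psi_1})\|_{L^1}\le Ce^{-ct}$. Moreover, $e^{-t\psi_2}$ is the Fourier transform of a probability measure. The identity $\chi/\psi=\int_0^\infty\chi e^{-t\psi_1}e^{-t\psi_2}dt$ proves (4.1).

Next let $\eta,\tilde\eta\in C_c^\infty(B_{1/2})$, with $\tilde\eta=1$ on the $2\tau$-neighbourhood of $\operatorname{supp}\eta$. Suppose $V=\tilde\eta W\in\mathcal C^t$. Let $\kappa_\tau=\kappa\mathbf 1_{\{|h|\ge\tau\}}$, and let $L_\tau$ have kernel $\kappa-\kappa_\tau$. Then
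$$L(\eta W)=\eta LW+\eta(\kappa_\tau*W)-\kappa_\tau*(\eta V)+VL_\tau\eta-\int_{|h|<\tau}(\eta(\cdot+h)-\eta)(V(\cdot+h)-V)\kappa(h)\,dh .$$
The first two terms are bounded by hypothesis. The next two lie in $\mathcal C^t$. The product in the last integral has $\mathcal C^{t-1}$ norm at most $C|h|^2\|V\|_{\mathcal C^t}$.

By (4.1), $\eta W\in\mathcal C^{\min\{t+\gamma,\sigma\}}$, with a corresponding bound. Start from $L^1\subset\mathcal C^{-n}$ and repeat finitely many times with nested cutoffs. ∎

**Proposition 4.2.** There are $\theta\in(0,\frac14)$ and $\varepsilon_0>0$ with the following property. If $u$ is a weak solution in $B_1$ and $E:=E(u,\ell)\le\varepsilon_0|q|^{p-1}$, then some affine $\ell'$ satisfies
$$E(u,\ell';\theta)\le\tfrac12E+C\big(|\mu|(B_1)+\omega|q|^{p-1}\big),\qquad|J(q')-J(q)|\le CE.$$

*Proof.* If $E=0$ or $|\mu|(B_1)+\omega|q|^{p-1}>\varepsilon_0E$, take $\ell'=\ell$ and use (E1). In the remaining case we claim that we can achieve
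$$E(u,\ell';\theta)\le E/2,\qquad|J(q')-J(q)|\le C_0E,$$
for constants $\theta,C_0$ specified below.

Suppose this fails for $\varepsilon_0=1/j$, for every $j$. After rotation and multiplication by constants, the counterexamples satisfy
$$q_j=\lambda_je_1,\qquad\lambda_j\to\infty,\qquad E(u_j,\ell_j)=\lambda_j^{p-2},\qquad\lambda_j^{2-p}|\mu_j|(B_1)+\lambda_j\omega_j\le1/j .$$
They are normalized. By Lemma 3.1, (W) and Vitali's theorem, along a subsequence $w_j\to W$ a.e., $A_j\rightharpoonup a$, and $G_j(|w_j|)\to|W|$ in $L^1_{\rm loc}(B_1)$. Moreover, with $B=B_{3/4}$,
$$\Phi_j=\lambda_j\big(J(h_1+\delta w_j/\lambda_j)-J(h_1)\big)\to(p-1)|h_1|^{p-2}\delta W\quad\text{in }L^1(B^2,|h|\,d\nu).$$

*The limit equation.* On $B_{1/2}\times B^c$, compare $\Phi_j$ with $\lambda_j(J(h_1+w_j(x)/\lambda_j)-J(h_1))$. By (2.1), the difference is at most
$$Cg_{j,h}(|w_j(y)|)+Cg_{j,h}(|w_j(x)|)\mathbf 1_{\{|w_j(x)|>\lambda_j|h_1|/2\}}.$$
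Hence
$$\big|\Phi_j-(p-1)|h_1|^{p-2}W(x)\big|\le Cg_{j,h}(|w_j(y)|)+\mathcal R_j,$$
where $\mathcal R_j\to0$ a.e. By (3.2),
$$0\le\mathcal R_j\le C\Theta(h)\max\{1,|h|^{p-2}\}\big(G_j(|w_j(x)|)+|W(x)|\big).$$
This majorant converges in $L^1(B_{1/2}\times B^c,\nu)$, so $\mathcal R_j\to0$ in that space.

Replace $W$ by $W\mathbf 1_B$. For $\varphi\in C_c^\infty(B_{1/2})$, the right side of (3.3) tends to zero. Using (3.1) for the term containing $w_j(y)$, we obtain
$$\Big|\iint\kappa(h)\,\delta W\,\delta\varphi\,dx\,dy\Big|\le C\|\varphi\|_{L^1}.$$
Thus $|LW|\le C$ in $B_{1/2}$. The other hypothesis of Lemma 4.1 holds, up to a constant, by (3.1) and Fatou's lemma. So the first order Taylor polynomial $\tilde\ell$ of $W$ at $0$ has coefficients bounded by $C$, and $|W-\tilde\ell|\le C|y|^{1+\gamma}$ in $B_{1/4}$.

*The new excess.* Put $\ell_j'=\ell_j+\tilde\ell$. Then $|J(q_j')-J(q_j)|\le C_0\lambda_j^{p-2}$, which fixes $C_0$.

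Let $z_j\in B_\theta$ be arbitrary, and pass to a subsequence with $z_j\to z$. We have $\ell_j'(z_j)=\ell_j(\tilde z_j)$, where $\tilde z_j=z_j+\tilde\ell(z_j)e_1/\lambda_j\to z$. The functions
$$I_j(y)=\lambda_j^{2-p}\big|J(u_j(y)-\ell_j'(z_j))-J(\ell'_j(y)-\ell_j'(z_j))\big|$$
converge a.e. in $B$ to $(p-1)|y_1-z_1|^{p-2}|W-\tilde\ell|$. They also satisfy
$$I_j\le Cg_{j,\tilde z_j-y}(|w_j(y)|)+C|y_1-\tilde z_{j,1}|^{p-2}(1+|y|)+C(1+|y|)^{p-1}.$$
Therefore $\int I_j\,d\pi\le C$, and $I_j$ is uniformly integrable on $B_{1/4}$ by Lemma 3.1(4). It follows that
$$\limsup_j\lambda_j^{2-p}E(u_j,\ell_j';\theta)\le C\theta^\gamma+C\theta^\gamma\sup_{|z|\le\theta}\int_{B_{1/4}}\frac{|y_1-z_1|^{p-2}|y|^{1+\gamma}}{(\theta+|y|)^{n+sp}}\,dy\le C\theta^\gamma\log\frac1\theta .$$
The constant does not depend on $\theta$ or on the sequence. Fixing $\theta$ so that the right side is less than $\frac12$ gives a contradiction. ∎

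**Corollary 4.3.** There are $\varepsilon_1,\alpha>0$ with the following property. Let $\mathcal L_av=f$ weakly in $B_1$, with $a\in\mathcal K$. Suppose $\frac12\le|q|\le1$ and $\varepsilon:=E(v,\ell)+\|f\|_{L^Q(B_1)}\le\varepsilon_1$. Then there is an affine $\ell_*$ with
$$|q_*-q|\le C\varepsilon,\qquad r^{1-p-n}\int_{B_r}|v-\ell_*|^{p-1}\le Cr^\alpha\quad(0<r\le1).$$

*Proof.* Here $\omega=0$ at every scale, and $r^{\gamma-n}\int_{B_r}|f|\le C\varepsilon r^{\gamma/2}$. Fix $\tau\in(\max\{\frac12,\theta^{\gamma/2}\},1)$. Iterating Proposition 4.2 gives $E(v,\ell_k;\theta^k)\le C\varepsilon\tau^k$ and $|J(q_k)-J(q)|\le C\varepsilon$. For small $\varepsilon_1$, these bounds keep its hypothesis valid at every step. Now apply Lemma 2.1. ∎

If $v$ is differentiable at $0$, then $\ell_*$ is necessarily its tangent function.

## 5. Translation invariant equations

**Lemma 5.1.** Let $R_j\to\infty$ and $a_j\in\mathcal K$. Suppose $\mathcal L_{a_j}v_j=f_j$ in $B_{R_j}$, with $f_j\to0$ in $L^1_{\rm loc}$. Suppose also that $v_j(0)=0$, that $v_j$ is $M$-Lipschitz on $B_{R_j}$, and that $\int_{B_{R_j}^c}|v_j|^{p-1}d\pi\to0$. Then a subsequence converges, locally uniformly and in $\mathcal T$, to an $M$-Lipschitz solution of $\mathcal L_av=0$ in $\mathbb R^n$, for some $a\in\mathcal K$.

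*Proof.* The convergence follows from the Arzelà–Ascoli theorem and $\int|y|^{p-1}d\pi<\infty$. For a test function $\varphi$, dominated convergence gives $J(\delta v_j)\delta\varphi\to J(\delta v)\delta\varphi$ in $L^1(\nu)$. Take a weak-$*$ limit of $a_j$. ∎

**Lemma 5.2.** Let $v$ be a $1$-Lipschitz solution of $\mathcal L_av=0$ in $\mathbb R^n$, with $a\in\mathcal K$. Suppose $v(0)=0$, $\partial_1v(0)=1$, and $|\nabla v-e_1|\le\frac14$ a.e. in $B_{1/2}$. Then $v=x_1$.

*Proof.* Let $\zeta=1-\partial_1v\ge0$. Suppose first that $\zeta=0$ a.e. on the open set $\{v\ne0\}$. Then $\nabla v=e_1$ there, and hence $v(te_1)=t$ for all real $t$. Letting $t\to\infty$ in
$$t-|x-te_1|\le v(x)\le|x+te_1|-t$$
gives $v=x_1$.

Otherwise there are $\rho,\tau\in(0,\frac18)$ and a bounded set $S$ of positive measure on which $\zeta\ge2\tau$ and $|v|\ge2\rho$. In particular $S\subset B_{2\rho}^c$. We derive a contradiction. In the rest of this proof, constants may depend on $v,\rho,\tau,S$, but not on the small parameters $t,k$.

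For $0<t<\rho$ put
$$\zeta_t(x)=1-\frac{v(x+te_1)-v(x)}t\in[0,2],\qquad\Xi=\frac{J(\delta v)-J(\delta v-t\,\delta\zeta_t)}t .$$
By translation invariance, $\iint a\,\Xi\,\delta\varphi\,d\nu=0$ for compactly supported Lipschitz $\varphi$.

*Step 1: the far field.* We claim that there are $k_0,c_0>0$ such that, for small $t$,
$$\int_{B_{2\rho}^c}a\,\Xi\,|h|^{-n-sp}dy\le-c_0\qquad\text{whenever }x\in B_\rho\text{ and }\zeta_t(x)\le k_0.\tag{5.1}$$
Fix such an $x$. Set $P(y)=(|\delta v|+t)^{p-2}$ and $\varrho(y)=|y|^{-n-sp}\mathbf 1_{B_{2\rho}^c}(y)$. Consider the finite numbers
$$X^+=\int_{\{\zeta_t\ge\tau\}}P\varrho\,dy,\qquad X^-=\int_{\{\zeta_t<\tau\}}P\varrho\,dy .$$
Let $k_0\le\tau/2$. By (2.1), $\Xi\le-cP$ where $\zeta_t(y)\ge\tau$, and $\Xi\le Ck_0^{p_-}P$ everywhere. So the integral in (5.1) is at most $-cX^++Ck_0^{p_-}X^-$. Also $X^+\ge c$ for small $t$, because $\zeta_t\to\zeta$ a.e. and $\rho\le|\delta v|\le C$ for $y\in S$.

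It remains to show that $X^-\le C(1+X^+)$. Put
$$H(y)=J(v(y)-v(x)),\qquad D(y)=\frac{H(y+te_1)-H(y)}t .$$
By (2.1), $|D|\le CP$ everywhere, and $D\ge cP$ where $\zeta_t<\tau$. Moreover,
$$\Big|\int D\varrho\,dy\Big|=\Big|\int H(y)\frac{\varrho(y-te_1)-\varrho(y)}t\,dy\Big|\le C .$$
This proves the bound on $X^-$. Now (5.1) follows by taking $k_0$ small.

*Step 2: the near field.* On $B_{2\rho}^2$ write $a\,\Xi\,|h|^{-n-sp}=\mathsf K\,\delta\zeta_t$, with a symmetric kernel
$$\mathsf K\approx(|\delta v|+t|\delta\zeta_t|)^{p-2}|h|^{-n-sp}.$$
There $|\delta v-h_1|\le|h|/4$ and $t|\delta\zeta_t|\le2|h|$. Hence $\mathsf K\ge c|h|^{-n-\sigma}$ for $h\in\Gamma$. We also have
$$\sup_{x\in B_{2\rho}}\int_{B_{2\rho}}|h|^2\,\mathsf K\,dy\le C .$$
This is immediate if $p\ge2$. If $p<2$, the bound $\partial_1v\ge\frac34$ gives $\int_{B_r(x)\cap B_{2\rho}}|\delta v|^{p-2}dy\le Cr^{n+p-2}$, and we sum over dyadic $r$.

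Let $\mathcal Q(f_1,f_2)=\iint_{B_{2\rho}^2}\mathsf K\,\delta f_1\,\delta f_2\,dx\,dy$. Take $\eta\in C_c^\infty(B_\rho)$ with $0\le\eta\le1$ and $\eta(0)=1$. For $0<k\le k_0$ and $l\ge0$ put
$$Z=\eta-\zeta_t/k,\qquad z_l=(Z-l)_+ .$$
The function $z_l$ vanishes outside $B_\rho\cap\{\zeta_t\le k\}$. The equation and (5.1) therefore give $\mathcal Q(\zeta_t,z_l)\ge2c_0\int z_l$. Consequently
$$\mathcal Q(z_l,z_l)+\frac{2c_0}k\int z_l\le\mathcal Q(\eta,z_l)\le\tfrac12\mathcal Q(z_l,z_l)+C|\{Z>l\}|.$$
By Plancherel's theorem and the lower bound on the cone, $\|z_l\|_{H^{\sigma/2}}^2\le C\mathcal Q(z_l,z_l)+C\|z_l\|_2^2$. Since $z_l\le1$, the Sobolev inequality yields
$$\|z_l\|^2_{L^{2n/(n-\sigma)}}+\frac1k\int z_l\le C|\{Z>l\}|.$$
Taking $l=0$ gives $|\{Z>\frac14\}|\le Ck$. For $l'>l$ we also get
$$|\{Z>l'\}|^{1-\sigma/n}\le C(l'-l)^{-2}|\{Z>l\}|.$$
The De Giorgi–Stampacchia iteration now gives
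$$\sup Z\le\tfrac14+C|\{Z>\tfrac14\}|^{\sigma/(2n)}\le\tfrac14+Ck^{\sigma/(2n)}.$$
Fix $k$ so that this is at most $\frac12$. Then $\zeta_t(0)\ge k/2$ for all small $t$, contradicting $\partial_1v(0)=1$. ∎

**Proposition 5.3.** For $a\in\mathcal K$, every globally Lipschitz solution of $\mathcal L_av=0$ in $\mathbb R^n$ is affine.

*Proof.* Suppose $v$ is not affine, and normalize $\|\nabla v\|_\infty=1$. Choose differentiability points $x_j$ whose tangent functions $\ell_j$ satisfy $\frac12\le|q_j|\to1$. Fix a small $\varepsilon_2\le\varepsilon_1$.

By scaling and (E3), $E(v,\ell_j;x_j,r)\to0$ as $r\to0$. If this excess stayed below $\varepsilon_2$ for all $r$, then Corollary 4.3 at scale $R\to\infty$ would give $v=\ell_j$. So it equals $\varepsilon_2$ at some radius $r_j$.

Apply Lemma 5.1 to $v_j=(v(x_j+r_j\,\cdot)-v(x_j))/r_j$. After a rotation, we obtain a $1$-Lipschitz entire solution $\bar v$ whose excess $E(\bar v,x\mapsto x_1)$ equals $\varepsilon_2$.

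Corollary 4.3 gives $r^{1-p-n}\int_{B_r}|v_j-q_j\cdot x|^{p-1}\le Cr^\alpha$, and this passes to the limit. Since $\bar v$ is Lipschitz, it is therefore differentiable at $0$ with gradient $e_1$.

For $z\in B_{1/2}$, apply (E1) and Corollary 4.3 on $B_{1/2}(z)$. If $\varepsilon_2$ is small, this gives $|\nabla\bar v-e_1|\le C\varepsilon_2\le\frac14$ a.e. in $B_{1/2}$. By Lemma 5.2, $\bar v=x_1$. This contradicts $\varepsilon_2>0$. ∎

We also need a qualitative Lipschitz statement. For the fractional $p$-Laplacian with bounded data, Lipschitz regularity is due to Biswas and Topp [BT].

**Proposition 5.4.** Let $U\in W^{s,p}(\mathbb R^n)$ have compact support, with $|U|^{p-1}\in L^Q$. If $a\in\mathcal K$ and $\mathcal L_aU\in L^Q(B_{1/2})$, then $U$ is Lipschitz in $B_{1/4}$.

*Proof. Step 1: Lipschitz approximations.* Let $J_-(t)=|t|^{p_--1}t$. Let $X$ be the reflexive space of functions on $\mathbb R^n$ with finite norm $[V]_{W^{s,p}}+\|V\|_{L^{1+p_-}}$. It embeds in $L^p$, as one sees by splitting $V$ into a mollification and a remainder.

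Put $F=\mathcal L_aU+J_-(U)\in X^*$. Its mollifications $F_j$ are bounded Lipschitz functions, and they are bounded in $L^Q(B_{1/3})$. They converge to $F$ in $X^*$, because translations act continuously on $aJ(\delta U)\in L^{p'}(\nu)$ and on $J_-(U)\in L^{1+1/p_-}$.

Solve $\mathcal L_aV_j+J_-(V_j)=F_j$ in $X$ by convex minimization. The $V_j$ are bounded in $X$. Testing the difference of the equations with $V_j-U$ gives
$$\int(J_-(V_j)-J_-(U))(V_j-U)\to0 .$$
Hence $V_j\to U$ a.e. along a subsequence.

Testing with $(\pm V_j-k)_+$, where $J_-(k)>\|F_j\|_\infty$, shows that $V_j$ is bounded. On its range, $J_-'\ge c_j>0$. Test the difference of the equations for $V_j(\cdot+z)$ and $V_j$ with
$$\big(V_j(\cdot+z)-V_j-C_j|z|\big)_+,\qquad\text{where }c_jC_j>\|\nabla F_j\|_\infty .$$
This shows that $V_j$ is $C_j$-Lipschitz.

*Step 2: a uniform bound.* Let $d(x)=\frac13-|x|$ and $S_j=\|d^{n+1}\nabla V_j\|_{L^\infty(B_{1/3})}$. It suffices to show that $S_j$ is bounded. Suppose instead that $S_j\to\infty$ along a subsequence.

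Choose differentiability points $x_j$ with $d(x_j)^{n+1}M_j\ge S_j/2$, where $M_j=|\nabla V_j(x_j)|$. Put
$$r_j=d(x_j)/2,\qquad v_j=\frac{V_j(x_j+r_j\,\cdot)}{M_jr_j}.$$
Then $|\nabla v_j(0)|=1$, $|\nabla v_j|\le2^{n+2}$ in $B_1$, and $\|v_j\|_{L^p(\mathbb R^n)}\le C\|V_j\|_{L^p}/S_j\to0$. Hence $v_j\to0$ uniformly in $B_1$. Also
$$|\mathcal L_{a(r_j\cdot)}v_j|\le r_j^\gamma M_j^{1-p}\big(1+|F_j(x_j+r_j\,\cdot)|\big)+|v_j|^{p-1}\to0\quad\text{in }L^Q(B_1).$$

The continuous function $\rho\mapsto\rho^{-1}\sup_{B_\rho}|v_j-v_j(0)|$ tends to $1$ as $\rho\to0$. It is also at most $2\|v_j\|_{L^\infty(B_1)}/\rho$. So it equals $\frac12$ at some $\rho_j\to0$.

The functions $\tilde v_j=(v_j(\rho_j\,\cdot)-v_j(0))/\rho_j$ satisfy the hypotheses of Lemma 5.1 with $R_j=1/\rho_j$. Indeed, their tails are $O(\rho_j^\gamma)$ and their data tend to zero in $L^Q$. By Proposition 5.3, a subsequence converges to a linear function $q\cdot x$, and $|q|=\frac12$ by the choice of $\rho_j$.

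Now (E3) and Corollary 4.3 give $\nabla\tilde v_j(0)\to q$. This contradicts $|\nabla\tilde v_j(0)|=1$. ∎

## 6. Proof of Theorem 1 and Corollary 2

We first treat the degenerate regime.

**Proposition 6.1.** For every $\varepsilon>0$ there is $K_\varepsilon$ with the following property. Let $u$ be a weak solution in $B_1$ with
$$\int|u|^{p-1}d\pi\le1,\qquad|\mu|(B_1)+\omega\le1/K_\varepsilon .$$
Then $E(u,\ell';\rho)\le\varepsilon$ for some $\rho\in[1/K_\varepsilon,\frac12]$ and some affine $\ell'$ with $|q'|\le K_\varepsilon$.

*Proof.* Suppose $u_j$ is a counterexample for $K_\varepsilon=j$. The pairs $(u_j,0)$ are normalized. By Lemma 3.1 and (W), along a subsequence we have $A_j\rightharpoonup a$ and $u_j\to v$, both a.e. and in $L^{p-1}_{\rm loc}(B_1)$. Also $J(\delta u_j)\to J(\delta v)$ in $L^1(B_\rho^2,|h|\,d\nu)$ for every $\rho<1$.

*Step 1: the limit has locally finite energy.* Let $N=\max\{1,|v(x)|,|v(y)|\}$. For $\beta>0$ put $\psi_\beta(t)=(1+|t|)^{\beta-1}t$, so that $|\delta\psi_\beta(v)|\approx_\beta N^{\beta-1}|\delta v|$.

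Test the equation for $u_j$ with $\eta\,\psi_\beta(T_ku_j)$, splitting the terms as in Step 1 of Lemma 3.1. Let $j\to\infty$, so that the measure term disappears, and then let $k\to\infty$. By Fatou's lemma, for $\rho<\rho'<1$,
$$\iint_{B_\rho^2}|\delta v|^pN^{\beta-1}d\nu\le C\iint_{B_{\rho'}^2}|\delta v|^{p-1}|h|N^\beta d\nu+C\int_{B_{\rho'}}(1+|v|)^{p-1+\beta},\tag{6.1}$$
where $C$ also depends on $\rho,\rho',\beta$.

For $b>0$, say that $(\mathrm P_b)$ holds if $\iint_{B_\rho^2}|\delta v|^pN^{b-p}d\nu<\infty$ for all $\rho<1$. By Lemma 3.1(1) and Fatou's lemma, it holds for every $b<p-1$. It implies $\psi_{b/p}(v)\in W^{s,p}_{\rm loc}$, and hence $|v|^{b(1+s/n)}\in L^1_{\rm loc}$.

Assume $(\mathrm P_b)$. Put $b'=b(1+\frac s{np})$, and suppose $\beta:=b'-p+1>0$. Young's inequality gives
$$|\delta v|^{p-1}|h|N^\beta\le|\delta v|^pN^{b-p}+|h|^pN^{b(1+s/n)}.$$
So the right side of (6.1) is finite, and $(\mathrm P_{b'})$ holds. Starting with $b$ just below $p-1$ and iterating, we find that $v\in W^{s,p}_{\rm loc}(B_1)$ and $v\in L^t_{\rm loc}(B_1)$ for all $t<\infty$.

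*Step 2: blow-up.* Let $U=\eta v$, where $\eta\in C_c^\infty(B_1)$ equals $1$ on $B_{3/4}$. Pass to the limit in the equation on $B_{3/4}^2$, and estimate the remaining region by the tail bound. This gives
$$|\langle\mathcal L_aU,\varphi\rangle|\le C\int(1+|U|^{p-1})|\varphi|\qquad(\varphi\in C_c^\infty(B_{1/2})).$$
By Proposition 5.4, $U$ is Lipschitz in $B_{1/4}$, and so $\mathcal L_aU$ is bounded there.

Apply Lemma 5.1 and Proposition 5.3 to $(U(\rho\,\cdot)-U(0))/\rho$ as $\rho\to0$. We obtain radii $\rho_i\to0$ and an affine $\ell'$ with $E(U,\ell';\rho_i)\to0$. Splitting the excess integral at $|y|=\frac12$,
$$\limsup_jE(u_j,\ell';\rho_i)\le E(U,\ell';\rho_i)+C(\ell')\rho_i^\gamma .$$
For a fixed large $i$, the right side is less than $\varepsilon$. This contradicts the choice of $u_j$ for large $j$. ∎

The two regimes combine into a single recursion.

**Proposition 6.2.** There is $K=K(n,s,p,\Lambda)$ with the following property. Let $u$ be a limit solution in $\Omega$, let $B_r\Subset\Omega$, let $\ell$ be affine, and put $E=E(u,\ell;r)$. Then there are $r'\in[r/K,r/2]$ and an affine $\ell'$ such that
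$$E(u,\ell';r')\le\tfrac12E+K\frac{|\mu|(\overline B_r)}{r^{n-\gamma}}+K\omega(0,r)\big(|q|^{p-1}+E\big),\qquad|J(q')-J(q)|\le KE.$$

*Proof.* We may take $r=1$ and $\ell(0)=0$. First let $u$ be a weak solution. We prove the claim with $|\mu|(B_1)$ in place of $|\mu|(\overline B_1)$.

If $E\le\varepsilon_0|q|^{p-1}$, use Proposition 4.2. Otherwise, taking $z=0$ in the excess gives
$$\int|u|^{p-1}d\pi\le E+C|q|^{p-1}\le C_1E .$$
Normalize $C_1E=1$, and let $\varepsilon=1/(2C_1)$. If $|\mu|(B_1)+\omega\le1/K_\varepsilon$, use Proposition 6.1. If not, take $\ell'=\ell$ and $r'=\frac12$. Then (E1) gives
$$E(u,\ell;\tfrac12)\le CE\le CK_\varepsilon\big(|\mu|(B_1)+\omega E\big).$$

For a limit solution, apply this to the approximating solutions, with the same $\ell$. The resulting slopes $q_j'$ are bounded. By (E2), so are the values $\ell_j'(0)$. Pass to a subsequence and use (E3). ∎

**Proof of Theorem 1.** Assume $x_0=0$. Start from $r_0=R/2$ and $\ell_0=c$, and iterate Proposition 6.2. Write
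$$E_k=E(u,\ell_k;r_k),\qquad m_k=r_k^{\gamma-n}|\mu|(\overline B_{r_k}),\qquad\omega_k=\omega(0,r_k),\qquad S_k=\sum_{i\le k}E_i .$$
The intervals $(r_k,2r_k)$ are disjoint, and $\omega_k\le C\omega(0,t)$ for $t\in(r_k,2r_k)$. Hence
$$\sum_{i\ge k}m_i\le C\,\mathbf I(0,2r_k),\qquad\sum_{i\ge k}\omega_i\le C\,\mathbf D(0,2r_k).\tag{6.2}$$
Since $q_0=0$, we have $|q_k|^{p-1}+E_k\le KS_k$. Therefore
$$E_{k+1}\le\tfrac12E_k+Km_k+K^2\omega_kS_k.\tag{6.3}$$
Summing and absorbing gives
$$S_{k+1}\le2E_0+2K\sum_im_i+2K^2\sum_{i\le k}\omega_iS_i .$$
By the discrete Gronwall inequality and (6.2),
$$\sum_kE_k\le P:=Ce^{C\mathbf D(0,R)}\big(E_0+\mathbf I(0,R)\big).$$
If $P=0$, then $u=c$. Otherwise Lemma 2.1 provides $\ell_{x_0}=\lim\ell_k$, with the required expansion and with $|\nabla u(x_0)|^{p-1}\le KP$. Finally, $E_0$ is comparable to the last term in (1.1). ∎

**Proof of Corollary 2.** Work locally, with $c=0$ and a fixed small $R$. Let $P(x)$ be the quantity above for the centre $x$. It is finite a.e., and $\ell_x(x)=u(x)$ a.e.

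(1) Lemma 2.1 gives $r^{1-p-n}\int_{B_r(x)}|u-\ell_x|^{p-1}\le CP(x)$ for $r\le R/2$. Comparing $\ell_x$ and $\ell_y$ on $B_{|x-y|}(x)$, we find that for nearby $x,y$ outside a null set,
$$|u(x)-u(y)|\le C|x-y|\big(P(x)+P(y)\big)^{1/(p-1)}.$$
The Riesz potential of a finite measure lies in $L^t_{\rm loc}$ for $t<n/(n-\gamma)$. So $P^{1/(p-1)}\in L^1_{\rm loc}$ when $p>2-\gamma/n$. Then $u$ is locally integrable and its difference quotients are uniformly integrable. Hence $u\in W^{1,1}_{\rm loc}$.

(2) and (3). Now $P$ may be replaced by a local uniform bound. By (6.2) and (6.3),
$$\Sigma_{k+1}\le\tfrac12\Sigma_k+C\,\mathbf I(x,2^{-k}R)+CP\,\mathbf D(x,2^{-k}R).$$
Thus $\Sigma_k\to0$ locally uniformly in $x$, and geometrically in case (3). Since $r_k\ge K^{-k}r_0$, Lemma 2.1 shows that
$$r^{1-p-n}\int_{B_r(x)}|u-\ell_x|^{p-1}\to0$$
locally uniformly, with a power rate in case (3).

Comparing $\ell_x$ and $\ell_y$ as before, the quantity
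$$|\nabla\ell_x-\nabla\ell_y|+\frac{|\ell_x(y)-\ell_y(y)|}{|x-y|}$$
tends to zero uniformly as $|x-y|\to0$, again with a power rate in case (3). So $x\mapsto\ell_x(x)$ is $C^1$, respectively $C^{1,\alpha}$.

Finally, if $\mu\in L^{n/\gamma,1}$, then $\mathbf I(x,r)\le C\int_0^{|B_r|}t^{\gamma/n}\mu^{**}(t)\,dt/t\to0$ uniformly. ∎

## 7. Proof of Theorem 3

By mollifying in $\log t$, we may replace $\varpi$ by a comparable smooth function with the same monotonicity properties and with $|t\varpi'|+|t^2\varpi''|\le C\varpi$.

We first work in one dimension, with kernel $|x-y|^{-1-sp}$. For small $\varepsilon>0$ define
$$b(r)=\exp\Big(\varepsilon\int_r^1\varpi(t)\frac{dt}t\Big),\qquad u(x)=x\,b(|x|),\qquad u_r(x)=\frac{u(rx)}{r\,b(r)} .$$
Then $u'(x)\to\infty$ as $x\to0$, and
$$\tfrac12\min\{1,|x|^{-\varepsilon}\}\le u_r'(x)\le\max\{1,|x|^{-\varepsilon}\}.$$
In particular, the functions $u_r$ are bounded in $W^{1,p}_{\rm loc}$ and have uniformly linear growth.

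*Step 1: the defect.* Put $\vartheta=\varepsilon\varpi(r)$. The assumptions on $\varpi$ give
$$\|u_r-x\|_{C^3([1/4,4])}\le C\vartheta,\qquad|u_r(x)-x|\le C\vartheta(1+|x|)^{1+\gamma/2}.$$
Let $S(x,y)=\delta u_r/(x-y)>0$. For $x\in[\frac12,2]$,
$$\mathcal L_1u_r(x)=2\,{\rm p.v.}\int(S^{p-1}-1)\frac{\operatorname{sgn}(x-y)}{|x-y|^{1+\gamma}}\,dy .$$
For $|x-y|<\frac14$, pair the points $y=x\pm t$. The difference $S(x,x-t)^{p-1}-S(x,x+t)^{p-1}$ and its $x$-derivative are $O(\vartheta t)$.

For $|x-y|\ge\frac14$, we have $c(1+|y|)^{-\varepsilon}\le S\le C$ and $\partial_xS=(u_r'(x)-S)/(x-y)$. Therefore
$$|S^{p-1}-1|+|\partial_xS^{p-1}|\le C\vartheta(1+|y|)^{\gamma/2+\varepsilon}.$$
It follows that $\|\mathcal L_1u_r\|_{C^1([1/2,2])}\le C\vartheta$. After rescaling, $\mathcal L_1u$ agrees away from $0$ with an odd function $f$ satisfying
$$|f(x)|+x|f'(x)|\le C\varepsilon\,\varpi(x)\,b(x)^{p-1}x^{-\gamma}\qquad(x>0).\tag{7.1}$$
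In particular, $f$ is locally integrable.

No distribution is concentrated at $0$. Indeed, if $\varphi_r$ is a test function multiplied by a cutoff at scale $r$ around $0$, then scaling gives
$$\iint|\delta u|^{p-1}|\delta\varphi_r|\,d\nu\le Cr^{1-\gamma}b(r)^{p-1}\to0.\tag{7.2}$$
So $\mathcal L_1u=f$ on $\mathbb R$.

*Step 2: cancelling the defect.* On $(0,\infty)$ write $f=\sum_{k\in\mathbb Z}f_k$, using a smooth dyadic partition of unity, with $f_k$ supported in $(2^{k-1},2^{k+1})$. Take $\psi\in C_c^\infty(\frac12,2)$ with integral $1$, and put $\psi_k=2^{-k}\psi(2^{-k}\cdot)$. Define
$$\Pi(x,y)=\sum_k\Big(f_k(x)\psi_k(y)+\psi_k(x)f_k(y)-\psi_k(x)\psi_k(y)\int f_k\Big).$$
Both marginals of $\Pi$ equal $f$, and $\Pi$ is supported where $\frac14\le x/y\le4$.

Define $H=0$ where $xy\ge0$, and
$$H(x,-y)=H(-y,x)=-\frac{\Pi(x,y)\,(x+y)^{1+sp}}{2\,(u(x)+u(y))^{p-1}}\qquad(x,y>0).$$
By the marginal identities,
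$$2\int H(x,y)J(\delta u)|x-y|^{-1-sp}dy=-f(x)\qquad(x\ne0).$$
Together with (7.2), this gives $\mathcal L_{1+H}u=0$ on $\mathbb R$.

By (7.1), $|H(X)|+|X||\nabla H(X)|\le C\varepsilon\varpi(|X|)$ for $X\in\mathbb R^2\setminus\{0\}$. Since $\varpi(t)/t$ is nonincreasing, this implies
$$|H(X)-H(Y)|\le C\varepsilon\varpi(|X-Y|).$$

*Step 3: conclusion.* In $\mathbb R^n$ take the function $u(x_1)$ and the coefficient $A(x,y)=1+H(x_1,y_1)$. We have
$$\int_{\mathbb R^{n-1}}|h|^{-n-sp}dh'=c|h_1|^{-1-sp}.$$
By Fubini's theorem, the weak formulation reduces to the one-dimensional one with test function $\int\varphi\,dx'$. For small $\varepsilon$ this proves part 1.

For part 2, take $A\equiv1$, $\mu=cf(x_1)\,dx$ and $\varpi(t)=1/\log(e^{2/\gamma}+1/t)$. By (7.1), for $r\le1$,
$$r^{\gamma-n}|\mu|(B_r(x))\le\begin{cases}C\,(\log(e/r))^{-1+C\varepsilon},&r\ge|x_1|/2,\\ C\,(r/|x_1|)^\gamma,&r<|x_1|/2.\end{cases}$$
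Choosing $\varepsilon$ with $\tau(1-C\varepsilon)>1$ completes the proof. ∎
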